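\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\Cp}{\mathbf C_p}
\newcommand{\Qb}{\overline{\mathbf Q}_p}
\newcommand{\Zb}{\overline{\mathbf Z}_p}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\fX}{\mathfrak X}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbb E}
\newcommand{\LT}{\chi_{\mathrm{LT}}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coker}{coker}
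\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Gauss sums and wild Galois structure]{Gauss sums and integral structure without tameness:\\ a proof of Chinburg's second conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Breuning's equivariant local epsilon constant conjecture for every Galois extension of $p$-adic fields, for every prime $p$. It follows that the global epsilon constant conjecture of Bley and Burns and Chinburg's $\Omega(2)$-conjecture hold for every Galois extension of number fields. This extends to arbitrary groups, base fields and ramification the relation between resolvents and Gauss sums that governs the integral trace forms of abelian fields.
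\end{abstract}

\maketitle

\section{Introduction}

Zhang \cite{Zh} shows that the integral trace lattice of an abelian number field is determined by its character group, together with the conductors and parities of the characters. No tameness is assumed. The proof rests on Leopoldt's theorem, which expresses the resolvents of a generator of the ring of integers as Gauss sums. The general question is whether Gauss sums control the integral structure of \emph{every} Galois extension $N/F$ of number fields.

For tame extensions this is Fr\"ohlich's conjecture, proved by Taylor \cite{Ta}: the class of $O_N$ in the class group of $\Z[\Gal(N/F)]$ is the root number class $W_{N/F}$. In 1985 Chinburg \cite{Ch} defined a class $\Omega(N/F,2)$ for all $N/F$, equal to the class of $O_N$ in the tame case. His second conjecture is that it always equals $W_{N/F}$. Bley and Burns \cite{BB} refined this to a conjectural formula for epsilon constants in terms of equivariant discriminants of lattices in $N$ and local cohomological terms. Breuning \cite{Br} reduced their conjecture to the vanishing of local invariants $R_{L/K}$, recalled in \S\ref{s:conj}.

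\begin{main}\label{A}
For every prime $p$ and every Galois extension $L/K$ of finite extensions of $\Q_p$, one has $R_{L/K}=0$.
\end{main}

\begin{main}\label{B}
Let $N/F$ be any Galois extension of number fields.
\begin{enumerate}
\item The global equivariant epsilon constant conjecture of Bley and Burns holds for $N/F$.
\item Chinburg's second conjecture holds: $\Omega(N/F,2)=W_{N/F}$.
\item The equivariant leading term conjectures of \cite{BrB} for $N/F$ at $s=0$ and at $s=1$ are equivalent.
\end{enumerate}
\end{main}

Corollary \ref{c:trace} gives the resulting formula for the equivariant discriminant of the trace form.

\subsection*{Previous results}
The obstructions were known to have finite order and to vanish for tame extensions \cite{BB,Br}. In the wild case the epsilon constant conjectures were known for:
\begin{itemize}
\item fields abelian over $\Q$, and fields abelian over $\Q_p$ with $p$ odd \cite{BB,Br,BF};
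\item $S_3$-extensions and certain dihedral and quaternion families, by work of Breuning (see \cite[\S1]{BC});
\item Galois extensions of $\Q$ of degree at most $15$ \cite{BD};
\item certain weakly ramified abelian extensions of unramified $p$-adic fields with inertia group of order $p$ \cite{BC}.
\end{itemize}
See also \cite{JN}. Nickel \cite{Ni} surveys the problem and describes Chinburg's conjecture as wide open. To my knowledge Theorem \ref{A} was open even for abelian extensions of a general $K$.

\subsection*{Method}
We represent all the $R_{L/K}$ by one function $u$ on Artin characters, and must show that $u$ is the determinant of a unit in a group ring. There are three steps.

First (\S\S\ref{s:hartogs}--\ref{s:abelian}), $u$ is an Iwasawa function on each connected family of linear characters. Lubin--Tate theory interpolates $u$ only along one curve in character space for each embedding of $K$. A theorem of Hartogs type shows that these curves suffice.

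Second (\S\ref{s:nonab}), every locally constant $\Z_p$-valued class function on a local pro-$p$ Galois group is an \emph{integral} combination of functions induced from abelian subquotients. It follows that $u$ is a determinant up to roots of unity.

Third (\S\ref{s:roots}), we remove the roots of unity by moving the extension in an algebraic family over the residue field.

The use of the integral logarithm to pass from abelian to nonabelian groups follows the strategy of \cite{Ta,RW,Kak}. Epsilon isomorphisms along the Lubin--Tate curve are studied, for analytic cohomology, in \cite{MSVW}. Proposition \ref{p:hartogs} is related to the question whether bounded functions on that curve come from measures \cite{AB,BSS,Co}; we do not need an answer to it. Highly ramified twists and Heisenberg relations, used in \S\ref{s:roots}, come from the theory of local constants \cite{De}.

\section{The conjecture}\label{s:conj}

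Fix $p$. Write $C$ for $\Cp$ viewed as a coefficient field with trivial Galois action, and $O^t$ for the integers of the maximal tame extension of $\Q_p$. For a finite extension $K\subset\Qb$ of $\Q_p$, let $d$ be its degree, $k=\F_q$ its residue field, and $\mu_K$ its group of $p$-power roots of unity. A hat on a multiplicative group denotes $p$-completion. Put
\[\Gamma_K=\widehat{K^\times}/\mu_K\cong\Z_p^{d+1}.\]
We identify linear characters of $G_K$ with characters of $K^\times$, uniformizers corresponding to arithmetic Frobenius elements $\Fr$. Characters have finite order, except for those parametrized by rigid spaces in \S\S\ref{s:hartogs}--\ref{s:abelian}.

For a profinite group $G$, let $\Ch(G)$ be the ring of virtual $\Qb$-characters of its finite quotients. Let $\Ch^0(G)$ consist of those with degree zero and trivial determinant. Put $\Det(x)(\rho)=\det\rho(x)$. For finite $G$,
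\[K_0(\Z_p[G],\Q_p)=\Hom_{G_{\Q_p}}(\Ch(G),\Qb^\times)/\Det(\Z_p[G]^\times).\]

The Galois Gauss sum $\tau_K$ is a homomorphism on $\Ch(G_K)$, inductive in degree zero. Let $\psi_K$ be the standard additive character, $\pi$ a uniformizer and $\delta$ a generator of the different of $K/\Q_p$. For linear $\chi$ of conductor exponent $n$,
\[\tau_K(\chi)=\sum_{a\in O_K^\times/U_K^{n}}\chi(a/\delta\pi^n)\,\psi_K(a/\delta\pi^n).\]

Let $L/K$ be Galois with group $G$. Extend each embedding $\sigma\colon K\to\Qb$ to an element $\tilde\sigma\in G_{\Q_p}$. The complex $R\Gamma(L,\Z_p(1))$ is perfect over $\Z_p[G]$, with $H^1=\widehat{L^\times}$ and $H^2=\Z_p$. Choose a normal basis generator $b\in p^2O_L$. Dividing $H^1$ by the free module $\exp(O_K[G]b)$ gives a perfect complex, which the valuation trivializes rationally. Let the function $\mathcal E_b$ represent its Euler characteristic, normalized so that a finite module $\coker x$ in degree one has class $\Det(x)$.

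Modulo $\Det(O^t[G]^\times)$, Breuning's invariant $R_{L/K}\in K_0(\Z_p[G],\Q_p)$ is represented by
\begin{equation}\label{e:R}
\rho\longmapsto
\frac{\tau_{\Q_p}(\Ind_K^{\Q_p}\rho)}{\Eul(\rho)}\cdot
\frac{\mathcal E_b(\rho)}{\sqrt{\operatorname{disc}K}^{\,\rho(1)}\prod_\sigma\Det\bigl(\sum_g\tilde\sigma(gb)g^{-1}\bigr)(\rho)};
\end{equation}
see \cite[\S2]{Br} or \cite[\S2]{BC}. The product over $\sigma$ is the norm resolvent. The second fraction represents the Euler characteristic of $R\Gamma(L,\Z_p(1))$ with respect to the valuation and the maps $\tilde\sigma\circ\log$, so its class is independent of $b$. For irreducible $\rho\neq1$,
\[\Eul(\rho)=1\ \text{ if $\rho$ is ramified},\qquad
\Eul(\rho)=\frac{1-\rho(\Fr)q^{-1}}{1-\rho(\Fr)^{-1}}\ \text{ otherwise}.\]
The value $\Eul(1)\in\Q^\times$ will not be needed.

We use the following known results.
\begin{itemize}
\item[(F1)] \cite[\S3]{Br} The class $R_{L/K}$ has finite order, is compatible with passage to subgroups and quotients of $G$, and vanishes if $L/K$ is tame.
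\item[(F2)] (Taylor; \cite[Theorem 10A]{Fr}) A $G_{\Q_p}$-equivariant element of $\Det(O^t[G]^\times)$ lies in $\Det(\Z_p[G]^\times)$.
\item[(F3)] (Wall \cite{Wa}; \cite[Theorem 7.3]{Ol}) If $P$ is a finite $p$-group, every element of finite order in $\Det(\Zb[P]^\times)$ is $\Det(\zeta g)$, with $\zeta$ a root of unity and $g\in P$.
\item[(F4)] (Oliver, Taylor; \cite[Theorem 6.6]{Ol}) Let $O$ be finite unramified over $\Z_p$ with Frobenius $\phi$, and put $\Phi(\sum a_gg)=\sum\phi(a_g)g^p$. The integral logarithm $(1-\Phi/p)\log$ maps $O[P]^\times$ onto the set of $O$-combinations $\sum a_g[g]$ of conjugacy classes with $\prod((-1)^{p-1}g)^{\Tr a_g}=1$ in $\{\pm1\}\times P^{\rm ab}$.
\end{itemize}

The representatives of $R_{L/\Q_p}$ form a compact set. So by (F1) there is a $G_{\Q_p}$-equivariant homomorphism
\[u\colon\Ch(G_{\Q_p})\to\Zb^\times\]
such that $u_K=u\circ\Ind_K^{\Q_p}$ represents $R_{L/K}$ for all $L/K$. We fix $u$.

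\section{Separate analyticity}\label{s:hartogs}

Let $\mathcal F$ be the Lubin--Tate group of a $p$-adic field with $[\pi](Z)=\pi Z+Z^q$. Let $\cT$ be its set of torsion points in the open unit disc over $C$. The bounded analytic functions on the disc form the ring $O_C[[Z]][1/p]$. Write $\|\cdot\|_r$ for the Gauss norm of radius $r$.

\begin{lemma}\label{l:sample}
A bounded analytic function $f$ satisfies $\|f\|_1=\sup_{\cT}|f|$. Each Taylor coefficient is, uniformly for $f\in O_C[[Z]]$, a limit of finite linear combinations of values of $f$ on $\cT$.
\end{lemma}

\begin{proof}
Let $f\in O_C[[Z]]$ and $P_n=[\pi^n]$. Weierstrass division gives $f=P_nQ_n+f_n$, with $Q_n\in O_C[[Z]]$ and
\[f_n=\sum_{P_n(y)=0}f(y)\frac{P_n(Z)}{(Z-y)P_n'(y)}.\]
Translation by $y$ preserves $P_n$, so $|P_n'(y)|=|\pi|^n$. For $r<1$ we have $\|P_n\|_r\le c_r|\pi|^n$, because $\pi^{-n}P_n\to\log_{\mathcal F}$. Hence
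\[\|f-f_n\|_r\le c_r|\pi|^n,\qquad \|f_n\|_r\le c_rr^{-1}\sup\nolimits_\cT|f|.\]
The first inequality proves the second assertion. Together they give $\|f\|_r\le c_rr^{-1}\sup_\cT|f|$. Apply this to the powers of $f$ to remove the constant, and let $r\to1$.
\end{proof}

\begin{lemma}\label{l:separate}
Let $\cT_1,\dots,\cT_s$ be torsion sets as above. Suppose that $F\colon\prod\cT_i\to O_C$ extends to a bounded analytic function in each variable when the others are fixed. Then $F$ is the restriction of a unique element of $O_C[[Z_1,\dots,Z_s]]$.
\end{lemma}

\begin{proof}
Expand $F=\sum_jF_j(y_2,\dots,y_s)Z_1^j$. By Lemma \ref{l:sample}, $F_j$ is $O_C$-valued and is a uniform limit of finite combinations of the functions $F(y_1,\cdot)$. By the same lemma, restrictions of bounded analytic functions to $\cT_i$ are closed under uniform limits. So $F_j$ satisfies the hypothesis in $s-1$ variables. Existence and uniqueness follow by induction.
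\end{proof}

An \emph{Iwasawa function} for $\Gamma\cong\Z_p^s$ is a function $\xi\mapsto\xi(x)$ on characters of $\Gamma$, with $x\in O_C[[\Gamma]]$.

Let $\cW$ be the open polydisc over $C$ of continuous characters of the additive group $O_K$. For $\sigma\colon K\to C$, let $\fX_\sigma\subset\cW$ be the subgroup of characters whose logarithm is a multiple of $\sigma$. It contains all torsion points of $\cW$. By \cite[Theorem 3.6]{ST}, it is isomorphic to the open disc with the Lubin--Tate group law of $\sigma K$.

\begin{proposition}\label{p:hartogs}
An $O_C$-valued function $F$ on the torsion points of $\cW$ that extends to a bounded analytic function on every $\fX_\sigma$ is an Iwasawa function.
\end{proposition}

\begin{proof}
Let $\mathrm m\colon\prod_\sigma\fX_\sigma\to\cW$ be multiplication. By Lemma \ref{l:separate}, $F\circ\mathrm m$ extends to an analytic function $\tilde F$ on $\prod\fX_\sigma$, bounded by $1$. The embeddings $\sigma$ are linearly independent, so $\ker\mathrm m$ consists of torsion points. By uniqueness, $\tilde F$ is invariant under $\ker\mathrm m$.

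Let $\cW_0=\{\exp(\sum s_\sigma\sigma):|s_\sigma|\le|p|^2\}$, and let $\cW_n$ be its preimage under $p^n$. These affinoids cover $\cW$ admissibly, and $\mathrm m$ identifies $\prod(\fX_\sigma\cap\cW_0)$ with $\cW_0$. Via $p^n$, the spaces $\prod(\fX_\sigma\cap\cW_n)$ and $\cW_n$ are finite \'etale torsors over $\cW_0$, under $\cW[p^n]^d$ and $\cW[p^n]$ respectively. So $\mathrm m$ makes the second the quotient of the first by $(\ker\mathrm m)[p^n]$. Thus $\tilde F$ descends to an analytic function on $\cW$ bounded by $1$, which is an element of $O_C[[O_K]]$.
\end{proof}

\section{Linear characters}\label{s:abelian}

\begin{theorem}\label{t:abelian}
For every $K$ and every linear character $\chi_0$ of $G_K$, the function $\xi\mapsto u_K(\chi_0\xi)$ is an Iwasawa function for $\Gamma_K$.
\end{theorem}

Call a uniformizer $\pi$ \emph{good} if $\pi^d/q$ is not a root of unity. All but finitely many are good; fix one. Let $(y_n)$ generate the Tate module of $\mathcal F$, and let $\LT$ be the Lubin--Tate character. Put $\alpha=\chi_0(\pi)$. Let $K'/K$ be unramified of degree $h$, with $\alpha^h=1$, and set
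\[L_n=K'(y_n),\qquad\cG=\Gal(L_\infty/K)=O_K^\times\times\langle\Fr\rangle,\qquad\Lambda=\Z_p[[\cG]].\]
Write $\gamma_a\in\cG$ for the element of the first factor with $\LT(\gamma_a)=a$. Let $U$ be the norm limit of the principal units of the $L_n$.

Choose $c$ so that $l=p^c\log\LT$ maps $\cG$ into $O_K$. For $\xi\in\fX=\fX_{\rm id}$ put $\chi_\xi=\chi_0\cdot(\xi\circ l)$.

\begin{proposition}\label{p:leaf}
For $\gamma\in\cG$, the function $\xi\mapsto(\chi_\xi(\gamma)-1)\,u_K(\chi_\xi)$ on torsion points extends to a bounded analytic function on $\fX$.
\end{proposition}

We prove this in \S\S\ref{ss:col}--\ref{ss:end}. After translating by a torsion point, we may assume that $\chi_0$ is ramified. Let $\Sigma$ be the finite set of $\xi$ with $\chi_\xi=1$. The curve $\fX$, the family $\chi_\xi$ and the points of $\Sigma$ are defined over a finite extension $E/\Q_p$ containing all conjugates of $K$.

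\subsection{The Coleman functional}\label{ss:col}
By \cite[Theorems 2.3, 3.6, 4.7]{ST}, a point $z$ of the disc corresponds to the character $x\mapsto\eta([x]z)$, where $\eta=\exp(\Omega\log_{\mathcal F})$ for a period $\Omega$. Every analytic function on the disc has the form $f(z)=\int_{O_K}\eta([x]z)\,d\lambda_f(x)$ for a locally $K$-analytic distribution $\lambda_f$. The continuous functionals of $f$ are exactly the integrals of locally $K$-analytic functions. Choose the generator $\delta$ of the different so that $\eta([x]y_n)=\psi_K(x/\delta\pi^n)$ for all $x$ and $n$.

Each $v=(v_n)\in U$ has a Coleman series $g_v\in O_{K'}[[Z]]^\times$, with
\[(\Fr^{-n}g_v)(y_n)=v_n,\qquad \prod_{[\pi]y=0}g_v(Z+_{\mathcal F}y)=(\Fr g_v)([\pi]Z).\]
Reduction identifies $U$ with $1+Zk'[[Z]]$, where $k'$ is the residue field of $K'$ \cite{Col}. Put $f_v=\sum_{j\bmod h}\alpha^{-j}\Fr^j\log g_v$. For $\chi=\chi_\xi$ define
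\[\Col_\chi(v)=\int_{O_K^\times}\chi(\gamma_x)\,d\lambda_{f_v}(x).\]
This is analytic in $\xi$ and continuous in $v$, and $\Col_\chi(\gamma v)=\chi(\gamma)\Col_\chi(v)$.

If $\chi$ factors through $\Gal(L_n/K)$, put
\[\ell_{\sigma,\chi}(v)=\sum_{g\in\Gal(L_n/K)}\chi(g)^{-1}\tilde\sigma(\log gv_n).\]
This is independent of $n$. For torsion $\xi\notin\Sigma$ we claim that
\begin{equation}\label{e:interp}
\Eul(\chi)\,\ell_{{\rm id},\chi}=\chi(\delta)\,\tau_K(\chi)\Col_\chi.
\end{equation}
Indeed,
\[\ell_{{\rm id},\chi}(v)=\alpha^{-n}\sum_{a\in(O_K/\pi^n)^\times}\chi(\gamma_a)^{-1}f_v([a]y_n),\]
and reciprocity sends $a$ to $\gamma_a^{-1}$. Suppose $\chi$ has conductor exponent $n\ge1$. Then $\alpha^{-n}\sum_a\chi(\gamma_a)^{-1}\psi_K(ax/\delta\pi^n)$ equals $\chi(\delta)\tau_K(\chi)\chi(\gamma_x)$ for units $x$, and vanishes for other $x$. This gives \eqref{e:interp}.

If $\chi$ is unramified, take $n=1$ and use $\sum_{[\pi]y=0}f_v(y)=\alpha f_v(0)$. This gives $\ell_{{\rm id},\chi}(v)=(1-\alpha^{-1})f_v(0)$ and $\Col_\chi(v)=(1-\alpha/q)f_v(0)$, and \eqref{e:interp} follows again.

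\begin{lemma}\label{l:nonzero}
$\Col_{\chi_\xi}\ne0$ for every $\xi\in\fX(C)$.
\end{lemma}

\begin{proof}
Put $w=1/Z$, and let $\varphi$ be substitution of $[\pi]Z$, so that $\varphi(w)=w^q/(1+\pi w^{q-1})$. Call a series in $wC[[w]]$ overconvergent if it converges on a disc of radius $>1$. By the duality recalled above, the formula $\int\theta\,d\lambda_f=\Res(a_\theta\,df)$ is a bijection between locally $K$-analytic functions $\theta$ with $\theta(0)=0$ and overconvergent series $a_\theta$. The operator $\varphi$ is adjoint to the trace $[\pi]_*$ on differentials. Therefore $\varphi(a_\theta)$ corresponds to $q\mathbf 1_{\pi O_K}(x)\theta(x/\pi)$. Let $a$ correspond to $\mathbf 1_{O_K^\times}(x)\chi(\gamma_x)$, where $\chi=\chi_\xi$.

Consider $\Psi=\Fr^{-1}[\pi]_*$ on the compact module $M=O_{K'}[[Z]]\,dZ$. Modulo $\pi$ it is the power of the Cartier operator given by
\[\sum_{n\ge1}c_nZ^n\frac{dZ}Z\longmapsto\sum_{n\ge1}c_{nq}^{1/q}Z^n\frac{dZ}Z.\]
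Solving recursively for coefficients shows that $1-\Psi$ is onto modulo $\pi$, hence onto. By Galois descent, the fixed space of $\Psi$ modulo $\pi$ is the $k$-span of the Cartier-fixed forms. By Cartier's theorem these are the $d\log g$ with $g\in1+Zk'[[Z]]$. Since $\Psi$ fixes each $d\log g_v$, successive approximation shows that the $d\log g_v$ span a dense $O_K$-submodule of $M^{\Psi=1}$.

Suppose $\Col_\chi=0$. Then the continuous functional $\beta\mapsto\sum_j\alpha^{-j}\Res(a\Fr^j\beta)$ on $M$ kills $M^{\Psi=1}$. So it is the composite of $1-\Psi$ with a continuous $O_K$-linear functional. The latter has the form $\sum_j\Res(b_j\Fr^j\beta)$ with $b_j\in wC\langle w\rangle$. Thus $b_j-\varphi(b_{j+1})=\alpha^{-j}a$, and $b=h^{-1}\sum\alpha^jb_j$ satisfies
\begin{equation}\label{e:b}
b-\alpha^{-1}\varphi(b)=a.
\end{equation}

We show that $b$ is overconvergent. For $r\ge1$ close to $1$, the elements $w^i\varphi(w)^j$ with $0\le i<q$ and $j\ge0$ form an orthogonal basis for $\|\cdot\|_r$, of norms $r^{i+qj}$. Define $\varrho$ by sending this element to $w^j$ if $i=0$ and to $0$ otherwise. Then $\varrho\varphi=1$ and $\|\varrho x\|_{r^q}\le\|x\|_r$. Equation \eqref{e:b} gives
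\[b=\alpha^n\varrho^nb-\sum_{i=1}^n\alpha^i\varrho^ia.\]
Fix a small $r>1$ such that $a$ converges on $|w|\le r$. If $b'$ is a polynomial truncation of $b$, then $\|\varrho^nb'\|_r\le\|b'\|_{r^{1/q^n}}\le2\|b\|_1$ for large $n$. So $b$ is a $\|\cdot\|_1$-limit of series whose $r$-norm is at most $\max(2\|b\|_1,\|a\|_r)$. Hence $b$ is overconvergent.

Write $b=a_\theta$. By \eqref{e:b}, $\theta(1)=1$ and $\theta(\pi x)=(q/\alpha)\theta(x)$. The Taylor series of $\theta$ at $0$ is therefore nonzero, and $q/\alpha$ is a power of $\pi$. Comparing valuations gives $q/\alpha=\pi^d$. This is impossible, since $\pi$ is good.
\end{proof}

\subsection{The other embeddings}
Put $\mathbb U=(B_{\rm cris}^+)^{\varphi=p}$. There is an exact sequence of Banach representations
\begin{equation}\label{e:fund}
0\to\Q_p(1)\to\mathbb U\to\Cp\to0.
\end{equation}
Over any finite extension of $K$, its connecting map is the usual exponential followed by the Kummer map.

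\begin{lemma}\label{l:H0}
If $\chi=\chi_\xi$ is defined over a finite extension of $E$, then $H^0(K,\mathbb U\otimes\chi^{-1})=0$.
\end{lemma}

\begin{proof}
Otherwise $\chi$ is crystalline, and $\varphi^{[k:\F_p]}$ acts on $D_{\rm cris}(\chi^{-1})$ by $q$. On inertia, a crystalline character is a product of integral powers of the conjugates of $\LT$. As $\chi$ is locally $K$-analytic, it equals $\LT^r$ on inertia for some $r\in\Z$. The Frobenius eigenvalue is then $\pi^r\alpha$, which differs from $q$ because $\pi$ is good.
\end{proof}

The Iwasawa cohomology of $\Z_p(1)$ along $L_\infty/K$ is computed by a bounded complex $P$ of finite free $\Lambda$-modules. For a continuous character $\chi$ of $\cG$ with values in an affinoid algebra $A$, one has $P\otimes_\Lambda A\simeq R\Gamma(K,A(\chi^{-1})(1))$ \cite[\S1.6]{FK}, \cite[\S1]{Po}. Away from the trivial character, the only cohomology of $P$ is $U$, in degree one. On $\fX\setminus\Sigma$ the fibres have no $H^0$, by Lemma \ref{l:H0}, and no $H^2$, by duality. So there
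\[\mathcal H=U\otimes_\Lambda\mathcal O_\fX\]
is a vector bundle of rank $d$, with fibres $H^1(K,\chi_\xi^{-1}(1))$. Bases of $P$ give a generator $\mathbf z$ of $\bigwedge^d\mathcal H$ on $\fX\setminus\Sigma$, meromorphic along $\Sigma$.

\begin{lemma}\label{l:exact}
There are sections $e_\sigma$ of $\mathcal H$ for $\sigma\ne{\rm id}$, meromorphic along $\Sigma$, such that
\begin{equation}\label{e:exact}
0\to\mathcal O^{d-1}\xrightarrow{(e_\sigma)}\mathcal H\xrightarrow{\Col}\mathcal O\to0
\end{equation}
is exact on $\fX\setminus\Sigma$. At torsion points, $\ell_{\sigma',\chi}(e_\sigma)$ is $1$ if $\sigma'=\sigma$ and $0$ otherwise.
\end{lemma}

\begin{proof}
Let $\operatorname{Sp}A$ be an affinoid of $\fX$ over $E$, with universal character $\chi$. On an open subgroup, $\chi=\exp(s\log\LT)$ with $s\in A$. Fix $\sigma\neq{\rm id}$ and put $B_\sigma=\Cp\widehat\otimes_{K,\sigma}A$.

The character $\LT$ has Hodge--Tate weight zero at $\sigma$. So there is $y\in\Cp\otimes_{K,\sigma}E$ with $(g-1)y=\log\LT(g)$ for $g$ in an open subgroup. By subtracting an algebraic approximation and shrinking the subgroup, we make $y$ as small as we like. Then $\exp(sy)$ is a unit of $B_\sigma$ on which an open subgroup acts by $\chi$. By the Ax--Sen--Tate theorem and Galois descent,
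\[D_\sigma=H^0(K,B_\sigma(\chi^{-1}))\]
is an invertible $A$-module that generates $B_\sigma(\chi^{-1})$ and commutes with specialization.

Hence $\tilde\sigma\otimes1$ induces an isomorphism $D_\sigma\otimes_AA_C\cong A_C$, where $A_C=C\widehat\otimes_EA$. Let $e_\sigma$ be the image of $1\in A_C$ under the connecting map of \eqref{e:fund}, tensored with $A(\chi^{-1})$. These sections glue. They come from the cohomology of $P\otimes A_C$, so they are meromorphic along $\Sigma$. By Lemma \ref{l:H0}, $\bigoplus D_\sigma\to\mathcal H$ is injective on the fibre at each closed point of $\operatorname{Sp}A$ outside $\Sigma$. It is therefore a subbundle there, and remains one over $C$.

If $\chi$ factors through $\Gal(L_n/K)$, the connecting map commutes with corestriction from $L_n$. So for $x\in L_n\otimes E$ it sends $\sum_g\chi(g)^{-1}gx$ to the class of $\exp x$. This gives the values $\ell_{\sigma',\chi}(e_\sigma)$.

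By Lemma \ref{l:nonzero}, it remains to prove $\Col(e_\sigma)=0$. We use Kato's explicit reciprocity law over the unramified base $K'$ \cite[II, Theorem 2.1.7]{Kato}. For $r,n\ge1$, it says that the image of $v\in U$ in $H^1(L_n,\LT^{-r}(1))$ has dual exponential
\[c_{r,n}\,(\partial^r\log\Fr^{-n}g_v)(y_n)\in L_n.\]
Here $\partial$ is the invariant derivation of $\mathcal F$, and $c_{r,n}\in K^\times$. Take $n$ to be the conductor exponent of $\chi_0$, and take $\chi_0$-components. The operator $\partial$ multiplies distributions by $\Omega x$. So the computation proving \eqref{e:interp} shows that $\Col_\chi$ is a multiple of $\exp^*$ for $\chi=\chi_0\LT^r$.

Now $\exp^*$ kills $H^1_e$, and $e_\sigma\in H^1_e$ because $\mathbb U\subset B_{\rm cris}^{\varphi=1}(1)$. For $r=(q-1)p^j$ with $j$ large, the characters $\chi_0\LT^r$ lie in our family and converge to $\chi_0$. So the meromorphic function $\Col(e_\sigma)$ on the disc is zero.
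\end{proof}

\subsection{Conclusion}\label{ss:end}

\begin{proof}[Proof of Proposition \ref{p:leaf}]
Compute the second fraction of \eqref{e:R} using the bases of $P$. For nontrivial $\chi$ of finite order this gives
\begin{equation}\label{e:u}
u_K(\chi)=c_0\,\epsilon(\chi)\,\frac{\tau_K(\chi)}{\Eul(\chi)\,\langle\bigwedge_\sigma\ell_{\sigma,\chi},\mathbf z\rangle}.
\end{equation}
Here $c_0$ is a constant, and $\epsilon$ agrees, on the nontrivial characters of each finite quotient $G$ of $\cG$, with a unit of $O_C[G]$. In particular $|\epsilon|=1$, and $(\chi(\gamma)-1)\epsilon(\chi)$ is given by an element of $O_C[[\cG]]$.

The sequence \eqref{e:exact} trivializes $\bigwedge^d\mathcal H$. Let $F$ be the image of $\mathbf z$. Explicitly, if $\mathbf z=v\wedge\bigwedge e_\sigma$, then $F=\Col(v)$. At a torsion point outside $\Sigma$, the pairing in \eqref{e:u} is $\ell_{{\rm id},\chi}(v)$. So \eqref{e:interp} gives
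\[u_K(\chi_\xi)=c_0\,\epsilon(\chi_\xi)\,\chi_\xi(\delta)^{-1}F(\xi)^{-1}.\]

The function $F$ is meromorphic, with zeros and poles only in $\Sigma$. It is invariant under translations that preserve $\chi_\xi$, so it has the same order $n$ at each point of $\Sigma$. A nowhere vanishing analytic function on the disc has constant absolute value. Hence $|F(z)|$ is a constant times $|z|^{n\#\Sigma}$ for $|z|$ near $1$. But $|u_K|=1$, and torsion points approach the boundary. So $F$ has no zeros or poles, and $F^{-1}$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:abelian}]
For $\gamma\in G_K^{\rm ab}$ put $u_\gamma(\chi)=(\chi(\gamma)-1)u_K(\chi)$. Apply Proposition \ref{p:leaf} to each conjugate field $\sigma K$, and then apply Proposition \ref{p:hartogs}. The map $l$ embeds $\Gamma_K/\pi^{\Z_p}$ as an open subgroup of $O_K$. It follows that $\xi\mapsto u_\gamma(\chi_0\xi)$ is an Iwasawa function for $\Gamma_K/\pi^{\Z_p}$, for every good $\pi$ and every $\chi_0$.

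Choose a basis $\pi,a_1,\dots,a_d$ of $\Gamma_K$, with the $a_i$ units and with $\pi$ and $\pi a_1$ good. Let $\lambda_0,\dots,\lambda_d$ be the dual basis. Each member of the basis $\lambda_0-\lambda_1,\lambda_1,\dots,\lambda_d$ kills a good uniformizer. Lemma \ref{l:separate}, applied to $d+1$ copies of the multiplicative group, now shows that $u_\gamma(\chi_0\xi)$ is given by an element $U_\gamma\in O_C[[\Gamma_K]]$.

If $\chi_0$ does not factor through $\Gamma_K$, choose $\gamma$ with trivial image in $\Gamma_K$ and $\chi_0(\gamma)\ne1$. Then $U_\gamma/(\chi_0(\gamma)-1)$ interpolates $u_K$, and it is integral by Lemma \ref{l:separate}.

Otherwise we may take $\chi_0=1$. Galois equivariance gives $U_\gamma\in\Z_p[[\Gamma_K]]$, and $(\gamma'-1)U_\gamma=(\gamma-1)U_{\gamma'}$. Choose $\gamma,\gamma'$ to be part of a basis of $\Gamma_K$. Unique factorization shows that $U_\gamma/(\gamma-1)$ lies in $\Z_p[[\Gamma_K]]$. It agrees with $u_K$ at every $\xi\ne1$. On unramified $\xi$, the function $u_K$ is an Iwasawa function in one variable, by the tame case of (F1). So the two also agree at $\xi=1$.
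\end{proof}

\section{Pro-$p$ groups}\label{s:nonab}

From now on $\cG=\cG_K$ is the maximal pro-$p$ quotient of $G_K$. An open subgroup $H$ with fixed field $F$ is $\cG_F$. We write $\mu_H=\mu_F$ and $\bar H=H^{\rm ab}/\mu_H=\Gamma_F$. If $\mu_H\ne1$, then $H$ needs at least three generators.

Closed subgroups of infinite index in $\cG$ are free pro-$p$ groups. Indeed, $\cG$ itself is free if $\mu_K=1$, and otherwise the fixed field has no $p$-torsion in its Brauer group; see \cite[Chapter VII]{NSW}.

\begin{proposition}\label{p:SW}
Every locally constant class function $\cG\to\Z_p$ is a finite sum of functions $\Ind_H^\cG f$, with $H$ open and $f\colon\bar H\to\Z_p$ locally constant.
\end{proposition}

\begin{proof}
These sums form a $\Z_p$-algebra, by Mackey's formula. If $\theta$ belongs to it, so does the indicator function of $\{\theta\equiv a\bmod p\}$, which is a polynomial in $\theta$. By compactness it suffices to separate conjugacy classes modulo $p$. So let $g\neq1$, and let $g'$ not be conjugate to $g$.

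\emph{Step 1: the centralizer $Z$ of $g$ is procyclic.} Free pro-$p$ groups of rank at least two have trivial centre, so it suffices to show that $Z$ is not open. If it were, we could choose an open $H\subset Z$ containing $g$, with $\bar H$ of rank at least three. The kernel of a surjection $H\to\Z_p$ killing $g$ would be free of rank at least two, with $g$ central. This is impossible. Let $h$ generate $Z$, and let $M$ be the fixed field of $Z$.

\emph{Step 2: there are an open $H_0\supset Z$ and a homomorphism $\lambda\colon H_0\to\Z_p$ with $\lambda(h)=1$.} The map $Z\to\F_p$ sending $h$ to $1$ extends to an open subgroup $H$. If it kills $\mu_H$, it lifts to $\Z_p$. Otherwise, $H$ has at least $p+1$ subgroups of index $p$ containing $h$, and at most one of them has more roots of unity than $H$. Pass to another one. The norm acts on its roots of unity as the $p$-th power, so the map now kills them and lifts. If $p=2$ and $\sqrt{-1}\in M$, we also shrink $H_0$ to fix $\sqrt{-1}$.

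\emph{Step 3: a chain of subgroups.} Consider $Z\subset H'\subset H\subset H_0$ open with $[H:H']=p$, and let $F'/F$ be the corresponding extension. Call this step \emph{bad} if a generator $s$ of $H/H'$ fixes the image of $h$ in $\bar H'$. We construct a chain $H_0\supset H_1\supset\cdots$ of steps that are not bad, with intersection $Z$.

Let $a_F\in\widehat{F^\times}$ be the image of $h$. It is not a $p$-th power, since $\lambda(h)=1$. In a bad step, $sa_{F'}/a_{F'}$ is an element of $\mu_{F'}$ of norm one. It therefore has order dividing $p$; for $p=2$ this uses our choice of $H_0$. It is not $1$, since otherwise $a_F=a_{F'}^p$ would be a $p$-th power in $\widehat{F^\times}$. So $\mu_F\ne1$, and
\[a_{F'}=\beta c,\qquad c\in\widehat{F^\times},\]
where $\beta$ is a suitable power of any given Kummer generator of $F'/F$. Taking norms gives $a_F=(-1)^{p-1}\beta^pc^p$. This determines $F'$, so at most one step from $F$ is bad.

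Suppose $F'/F$ is bad, and choose another step $F''/F$. Then $F'F''/F''$ is not bad. For otherwise $a_{F'F''}\in\widehat{F'^\times}\widehat{F''^\times}$, and its norm $a_F$ would be a $p$-th power. Thus any degree $p$ extension of $F$ in $M$ lies in a field reached by at most two steps that are not bad. By induction on the degree, any finite subextension of $M$ lies in a field reached by such steps. This gives the chain.

\emph{Step 4: separation.} For $y\in\{g,g'\}$, let $X_n(y)$ be the set of $x\in\cG$ such that $x^{-1}yx$ lies in $H_n$ and has the same image as $g$ in $\bar H_n$. These closed sets decrease with $n$. As $\lambda$ is injective on $Z$, their intersection is $\{x:x^{-1}yx=g\}$. So for large $n$ we have $X_n(g')=\emptyset$ and $X_n(g)\subset H_0$.

If $x\in X_n(g)\cap H_i$ with $i<n$, then $x$ fixes the image of $g$ in the torsion-free group $\bar H_{i+1}$. It then fixes the image of $h$, so $x\in H_{i+1}$. Hence $X_n(g)=H_n$. Let $f$ be the indicator function of a small enough open neighbourhood of $g$ in $\bar H_n$. Then $\Ind f(g)=1$ and $\Ind f(g')=0$.
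\end{proof}

For a homomorphism $v\colon\Ch(\cG)\to\Zb^\times$, put $v_H=v\circ\Ind_H^\cG$. Call $v$ \emph{admissible} if it satisfies two conditions:
\begin{itemize}
\item it is Galois equivariant over $O[1/p]$, for some finite unramified extension $O$ of $\Z_p$;
\item for each open $H$ and each linear character $\chi$ of $H$, the function $\xi\mapsto v_H(\chi\xi)$ is an Iwasawa function for $\bar H$.
\end{itemize}
This function is then given by a unit of $O[\chi][[\bar H]]$, and has a reduction in $\overline\F_p[[\bar H]]$. The functions $\Det(x)$ with $x\in O[[\cG]]^\times$ are admissible. By Theorem \ref{t:abelian}, so is $\rho\mapsto u_K(\omega\rho)$, for any linear character $\omega$ of order prime to $p$.

\begin{lemma}\label{l:red}
If $v$ is admissible, the reduction of $\xi\mapsto v_H(\chi\xi)$ is independent of $\chi$.
\end{lemma}

\begin{proof}
Twisting by a character of $\bar H$ does not change a reduction. So the reduction depends only on $\chi|_{\mu_H}$. Let $H'\subset H$ correspond to an unramified extension of degree $p^n$, so large that the norm kills $\mu_{H'}$. Then $\chi|_{H'}$ factors through $\bar H'$, and
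\[v_{H'}\bigl((\chi\xi)|_{H'}\bigr)=\prod_{\eta\in(H/H')^\vee}v_H(\chi\eta\xi).\]
The reduction of the left side is independent of $\chi$. The characters $\eta$ kill $\mu_H$, so the reduction of the right side is the $p^n$-th power of the one in question. Finally, $\overline\F_p[[\bar H]]$ is reduced.
\end{proof}

\begin{proposition}\label{p:t}
Let $v$ be admissible. After enlarging $O$, we can write $v=t\cdot\Det(x)$ with $x\in O[[\cG]]^\times$, where $t$ takes values in $\mu_{p^\infty}$, $t(1)=1$, and $t_H(\chi)$ depends only on $\chi|_{\mu_H}$ for linear $\chi$.
\end{proposition}

\begin{proof}
Let $\phi\in G_{\Q_p}$ be a Frobenius lift fixing $\mu_{p^\infty}$, and let $\psi^p$ be the Adams operation. Put
\[w(\rho)=v(\rho)^p/\phi\bigl(v(\psi^p\rho)\bigr).\]
We first show that $\xi\mapsto w(\Ind_H^\cG\xi)$ lies in $1+pO[[\bar H]]$.

If $[J':J]=p$ and $\rho$ is a representation of $J$, with tensor induction $\operatorname{Ten}\rho$, then
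\[\psi^p\Ind_J^{J'}\rho=\Ind_J^{J'}\psi^p\rho+\sum_{\eta\in(J'/J)^\vee}(1-\eta)\operatorname{Ten}\rho.\]
This is clear on $J$, and at $g\notin J$ both sides have trace $p\Tr\rho(g^p)$. Apply it along a chain from $H$ to $\cG$. Tensor induction preserves monomial representations. So $\psi^p\Ind\xi-\Ind\xi^p$ is a sum of terms $\Ind_{J}^\cG((1-\eta)\cdot\xi\circ\lambda)$, where $J$, $\eta$ and $\lambda\colon J\to\bar H$ are independent of $\xi$.

By Lemma \ref{l:red}, $v$ of each such term has reduction $1$. Thus $v(\psi^p\Ind\xi)$ is an Iwasawa function with the same reduction as $v_H(\xi^p)$. Its coefficients lie in $O$, by equivariance. Since $\phi(v_H(\xi^p))$ and $v_H(\xi)^p$ have the same reduction, the claim follows.

Extend $p^{-1}\log w$ to a linear functional on locally constant class functions. By the claim, it is $O$-valued on the functions $\Ind f$ of Proposition \ref{p:SW}. Hence it is an $O$-valued measure on conjugacy classes.

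The obstruction in (F4) to this measure being an integral logarithm lies in $\langle(-1)^{p-1}\rangle\times\cG^{\rm ab}$. It dies in $\bar\cG$, because $v$ is given by a unit of $O[[\bar\cG]]$ on characters of $\bar\cG$. So it has finite $p$-power order, and an unramified extension of $O$ of large $p$-power degree kills it. By (F4) and compactness, the measure is the integral logarithm of some $x\in O[[\cG]]^\times$.

Put $t=v/\Det(x)$. Then $p\log t(\rho)=\phi\log t(\psi^p\rho)$. This gives $\log t(1)=0$. Iterating $\psi^p$ turns $\rho$ into a multiple of $1$, so $\log t=0$. Thus $t$ is admissible, and its values are roots of unity.

By (F3) and Lemma \ref{l:red}, we have $t_H(\chi\xi)=t_H(\chi)\xi(g_H)$ with $g_H\in\bar H$ independent of $\chi$, and $t_H(\chi-1)\in\mu_{p^\infty}$. Multiply $x$ by a root of unity and a group element to arrange $t(1)=1$ and $g_\cG=1$. Since $\Ch(\cG)$ is generated by $1$ and the $\Ind_H^\cG(\chi-1)$, all values of $t$ lie in $\mu_{p^\infty}$.

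Finally, suppose $[H':H]=p$ and $g_{H'}=1$. For characters $\xi$ of $\bar H'$, the value $t_H(\xi|_H)=\prod_\eta t_{H'}(\eta\xi)$ is independent of $\xi$. So $g_H$ dies in $\bar H'$. Also $g_H$ is $H'$-invariant, so applying the transfer gives $g_H^p=1$. Hence $g_H=1$, and by induction this holds for all $H$.
\end{proof}

Write $t_{K,\omega}$ for a function $t$ attached in this way to $\rho\mapsto u_K(\omega\rho)$. By (F3), its restriction to $\Ch^0(\cG_K)$ is independent of choices. For the same reason, this restriction is compatible with induction from open subgroups of $\cG_K$.

\section{Removing the roots of unity}\label{s:roots}

\begin{theorem}\label{t:roots}
One can choose $t_{K,\omega}=1$.
\end{theorem}

If $\mu_K=1$, then all $\mu_H$ are trivial and the theorem follows from Proposition \ref{p:t}. So assume $\mu_K\ne1$. Let $K_m/K$ be unramified of degree $m$, with residue field $k_m$.

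\begin{lemma}\label{l:descent}
Let $\rho\in\Ch^0(\cG_K)$. If $t_{K_m,\omega}(\rho|_{K_m})=1$ for all large primes $m$, then $t_{K,\omega}(\rho)=1$.
\end{lemma}

\begin{proof}
By induction of characters and (F3),
\[t_{K_m,\omega}(\rho|_{K_m})=\prod_{\eta\in\Gal(K_m/K)^\vee}t_{K,\omega\eta}(\rho).\]
The factors are $p$-power roots of unity in $\Q_p^{\rm ur}(\rho)$, so they have bounded order. Choose a power $q_0>1$ of $p$ with $\omega^{q_0}=\omega$. By equivariance under $\phi$, the factors are constant on the orbits of $\eta\mapsto\eta^{q_0}$. Let $m$ be a prime divisor of the value at $q_0$ of the $p^n$-th cyclotomic polynomial. Then $m>p^n$, and each orbit other than $\{1\}$ has size $p^n$. For large $n$, the product is therefore $t_{K,\omega}(\rho)$.
\end{proof}

\subsection{Families of extensions}
Let $Y$ be a smooth, geometrically connected affine variety over $k$. We freely replace it by nonempty affine open subsets. Let $A$ be the perfection of its coordinate ring, and $\kappa$ the fraction field of $A$. As $Y$ shrinks, the direct limit
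\[\cK=\varinjlim K\otimes_{W(k)}W(A)\]
is a henselian discretely valued field with residue field $\kappa$. A homomorphism $j\colon G_\cK\to G$ to a finite group spreads out over $Y$. It specializes at $x\in Y(k_m)$ to a homomorphism $j_x\colon G_{K_m}\to G$.

Let $\Pi$ be a finite abelian quotient of $\pi_1(Y)$, and $\Pi^0$ the image of the geometric fundamental group. By Chebotarev's theorem, for large $m$ the Frobenius elements $\Fr_x$ of the points $x\in Y(k_m)$ fill a coset of $\Pi^0$.

Call a function $f$ from $\coprod_mY(k_m)$ to an abelian group $Q$ \emph{affine} if, after shrinking $Y$, there are such a $\Pi$ and a homomorphism $\Theta\colon\Pi^0\to Q$ with
\[f(x)/f(x')=\Theta(\Fr_x/\Fr_{x'})\qquad\text{for all large $m$ and all }x,x'\in Y(k_m).\]
Products of affine functions are affine. If $f$ takes values in a subgroup of $Q$, so does $\Theta$.

Here is the basic example. Let $O'$ be the integers of a finite extension $E'/\Q_p$, with uniformizer $\varpi$. For $a\in(W(A)\otimes E')^\times$ and $N\ge1$, the function
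\begin{equation}\label{e:norm}
x\longmapsto N_{W(k_m)\otimes E'/E'}\bigl(a(x)\bigr)\in E'^\times/(1+p^NO')
\end{equation}
is affine. To see this, shrink $Y$ so that $a$ is a unit times a power of $\varpi$ on each factor of $W(A)\otimes O'$. The unit defines a map from the perfection of $Y$ to the connected group $(W_N\otimes O')^\times$. Pull back the Lang isogeny along this map.

For a finite $p$-group $G$, put
\[Q(G)=\Hom(\Ch^0(G),\Qb^\times)\big/\Det(\Zb[G]^\times)|_{\Ch^0(G)}.\]
For large $N$, functions with values in $1+p^N\Zb$ are trivial in $Q(G)$, since they are determinants of central elements close to $1$.

The group $\Hom(\Ch^0(G),\mu_{p^\infty})$ embeds in $Q(G)$. Indeed, suppose $\Det(y)$ has finite order on $\Ch^0(G)$, and scale $y$ to have augmentation $1$. Then $\Det(y)$ has finite order on $\Ch(G)$. By (F3) it is trivial on $\Ch^0(G)$.

\begin{lemma}\label{l:groups}
Assume that $E'$ splits the $p$-group $G$. Let $\bB$ be a commutative unipotent perfect algebraic group over $\kappa$ with an action of $O'[G]$, and suppose $\bB(\bar\kappa)$ is cohomologically trivial for $G$. Then the Euler characteristic of $R\Gamma(k_m,\bB_x)$, viewed in $Q(G)$, is an affine function of $x$.
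\end{lemma}

\begin{proof}
Let $e$ be a primitive idempotent of $W(k)\otimes O'$, and let $T$ be the least power of the Witt Frobenius that fixes $e$. Put $V=e(W\otimes O')$, a functor on perfect $k$-algebras. Let $\bE$ be the $\varpi$-adic completion of the twisted Laurent ring $V(\kappa)[T^{\pm1}]$. It is noetherian. The ring $\bE/\varpi$ is a twisted Laurent ring over a field, hence left and right Euclidean.

By Dieudonn\'e theory \cite[V, \S1]{DG} with Frobenius inverted, and Morita equivalence, the functor
\[\bB\longmapsto D=\Hom_{O'}(\bB,V[1/p]/V)\]
is an exact anti-equivalence from commutative unipotent perfect groups with $O'$-action to finitely generated $\bE$-modules killed by a power of $p$. Its inverse is $\Hom_\bE(-,V[1/p]/V)$. By exactness, $D$ is cohomologically trivial.

\emph{Step 1: a square presentation.} A surjection $(\bE[G]/p^N)^n\to D$ expresses $\bB$ as the kernel of a surjection between connected, cohomologically trivial groups. So we may assume $\bB$ connected. Then $D$ has no nonzero submodule of finite length over $V(\kappa)$, since it would correspond to an \'etale quotient of $\bB$. Hence $D[\varpi]$ is torsion-free over $\bE/\varpi$.

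Choose an exact sequence $0\to M\to\bE[G]^n\to D\to0$. Cohomological triviality gives $D_G\cong D^G$ and $H_1(G,D)=0$. We obtain an exact sequence
\[0\to D^G[\varpi]\to M_G/\varpi\to(\bE/\varpi)^n.\]
So $M_G/\varpi$ is torsion-free, hence free. Lift a basis to a map $\bE[G]^{n'}\to M$. The module $M/\varpi$ is cohomologically trivial, hence free over $\F_p[G]$. Our map is bijective modulo $\varpi$ on coinvariants, hence bijective modulo $\varpi$, hence bijective. As $D$ is torsion, $n'=n$.

It follows that $\bB$ is the kernel on $(V[1/p]/V)[G]^n$ of a matrix $\Xi$ over $\bE[G]$ that is invertible over $\bE[G][1/p]$. Equivalently, $\bB$ is the cokernel of $\Xi$ on $V[G]^n$. The Euler characteristic at an irreducible $\rho$ is therefore the $O'$-determinant of the specialization of $\rho(\Xi)$ on $V(k_m)^{n\rho(1)}$.

Only $\Xi$ modulo a fixed large power of $p$ matters here, because $\Xi^{-1}$ has bounded denominators. To that precision, $\Xi$ and the identities below involve finitely many coefficients. So they spread out over $Y$.

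\emph{Step 2: factorization.} If $\rho(\Xi)$ is singular modulo $\varpi$, Euclidean row operations make one row divisible by $\varpi$, and we divide that row by $\varpi$. This strictly enlarges the row module, so the process stops. The cokernel is then both $\varpi$-torsion-free and killed by a power of $\varpi$, so the matrix is invertible.

Now apply Euclidean reduction modulo $\varpi$, followed by successive approximation. To any fixed precision, this writes $\rho(\Xi)$ as a product of elementary matrices and of diagonal matrices whose only entry different from $1$ is one of
\[\varpi,\qquad T^{\pm1},\qquad a\in V(\kappa)^\times,\qquad 1+\varpi aT^i\quad(a\in V(\kappa),\ i\ne0).\]

Elementary matrices have determinant $1$. The determinants of $\varpi$ and $T$ depend only on $m$. The determinant of $a$ has the form \eqref{e:norm}. After extension of scalars, $aT^i$ is an integral weighted permutation matrix whose cycles have length at least $m/|i|$. So the determinant of $1+\varpi aT^i$ tends to $1$ as $m\to\infty$, uniformly in $x$. This proves the lemma.
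\end{proof}

\begin{proposition}\label{p:affine}
Let $j\colon G_\cK\to G$ be a homomorphism to a finite $p$-group. Suppose the image of inertia lies in an abelian subgroup of index $1$ or $p$. For $\rho\in\Ch^0(G)$, the function $x\mapsto t_{K_m,\omega}(\rho\circ j_x)$ is affine.
\end{proposition}

\begin{proof}
Let $\xi$ be a character of very large order of the cyclotomic $\Z_p$-extension of $K$. Put $\nu=\omega\xi$ and $\Delta=G_K/\ker\nu$. Let $\cL/\cK$ be the Galois algebra with group $G\times\Delta$ defined by $j$ and $\nu$. Choose a normal basis generator $b\in p^2O_\cL$, and choose $E'$ splitting $G\times\Delta$. The ring $O_\cL$ is obtained from \'etale extensions and Eisenstein equations. So after shrinking $Y$, it specializes to the integers of the Galois algebra $\cL_x/K_m$, and $b$ specializes to a normal basis generator.

By Proposition \ref{p:t}, twisting by $\xi$ does not change $t_{K_m,\omega}$. Hence the functions $\rho\mapsto t_{K_m,\omega}(\rho\circ j_x)$ and $\rho\mapsto u_{K_m}(\nu\cdot\rho\circ j_x)$ have the same class in $Q(G)$. It suffices to show that this class is affine. We use \eqref{e:R}, which extends to Galois algebras by induction. The factor $\Eul$ is $1$, since no constituent is unramified. Three factors remain.

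\emph{The Gauss sum.} Let $n$ be the conductor exponent of $\nu$. Choose $c\in K^\times$ with $\nu(1+y)=\psi_K(-cy)$ whenever $2v_K(y)\ge n$. The same relation holds over unramified extensions of $K$. Over those fields, characters $\chi$ of order dividing $|G|$ have bounded conductor exponent, which we may assume is at most $n/2$. Averaging the Gauss sum over $U^{\lceil n/2\rceil}$ leaves only the terms in $cU^{\lfloor n/2\rfloor}$. So $\tau(\chi\nu)=\chi(c)\tau(\nu)$.

By hypothesis, $\rho\circ j_x$ is a combination of characters $\chi-1$ of $K_m$ and inductions of such characters from $K_{pm}$. Hence its twist by $\nu$ has Gauss sum $\det(\rho\circ j_x)(c)=1$.

\emph{The norm resolvent.} Since $\det(\rho\nu)=1$, the resolvent of $b$ at $\rho\nu$ is Galois invariant. It therefore lies in $(\cK\otimes E')^\times$. Its norm has the form \eqref{e:norm}.

\emph{The Euler characteristic.} Let $\breve K$ be the completed maximal unramified extension of $K$, and put
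\[\mathcal A_x=(\cL_x\otimes_{K_m}\breve K)^\times\big/\exp(O_{\breve K}[G\times\Delta]b_x).\]
This module is cohomologically trivial. The complex $\Fr-1\colon\mathcal A_x\to\mathcal A_x$ represents the fundamental class up to sign, so it computes $\mathcal E_{b_x}$ away from the trivial character; see \cite[XIII, \S5]{LF} and \cite[\S VI]{Ch}. Its $\nu$-part is $\Fr-1$ acting on $(\mathcal A_x\otimes O'(\nu^{-1}))^\Delta$, which is cohomologically trivial for $G$.

These invariants come from the principal units. Indeed, inertia meets $\Delta$ nontrivially, and it acts trivially on the valuations and residue fields. After tensoring with $O'$, the value groups and the multiplicative groups of the residue fields are torsion-free, so they contribute no invariants.

Let $\mathbf U$ be the perfect Greenberg group over $\kappa$ of the principal units of $\cL$, modulo the exponential of $O_\cK[G\times\Delta]b$. Put $\bB=(\mathbf U\otimes O'(\nu^{-1}))^\Delta$. The $\nu$-part above is $R\Gamma(k_m,\bB_x)$. The same argument over $\bar\kappa$ shows that $\bB(\bar\kappa)$ is cohomologically trivial. So Lemma \ref{l:groups} applies.
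\end{proof}

We also need a family of characters whose restrictions to $\mu_K$ vary.

\begin{lemma}\label{l:family}
There are an open set $Y_1\subset\mathbf A^1_k$, a character $\chi$ of $p$-power order of the corresponding group $G_\cK$, and a geometrically surjective homomorphism $\lambda\colon\pi_1(Y_1)\to\mu_K^\vee$, such that $\chi_x|_{\mu_K}=\lambda(\Fr_x)$ for all $x\in Y_1(k_m)$.
\end{lemma}

\begin{proof}
First, $H^2(\cK,\Q_p/\Z_p)=0$. Both $G_\kappa$ and the inertia group $I$ have $p$-cohomological dimension at most one, so this group is $H^1(\kappa,H^1(I,\Q_p/\Z_p))$. By Serre's class field theory \cite{Se}, $H^1(I,\Q_p/\Z_p)$ is a union of successive extensions of copies of $\operatorname{Ext}^1(\mathbf G_a,\Q_p/\Z_p)\cong\bar\kappa$. Now use additive Hilbert 90.

Let $\zeta$ generate $\mu_K$, of order $p^n$. Use it to identify $\mu_K$ and $\mu_K^\vee$ with $\Z/p^n$. The vanishing just proved shows that the Bockstein map $H^1(\cK,\Q_p/\Z_p)\to H^2(\cK,\Z/p^n)$ is onto. In other words, every Brauer class killed by $p^n$ is a cyclic algebra $(\chi,\zeta)$.

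Choose $\lambda$ by Artin--Schreier--Witt theory, and choose $\chi$ with $(\chi,\zeta)=(\lambda,\pi)$. This equality spreads out. Taking invariants at $x$ gives the assertion.
\end{proof}

\subsection{Three relations}
For a large prime $m$ we have $\mu_{K_m}=\mu_K$.

\begin{lemma}\label{l:mult}
For linear characters $\chi,\chi'$ of $\cG_K$, we have $t_{K,\omega}((\chi-1)(\chi'-1))=1$.
\end{lemma}

\begin{proof}
Take $Y=Y_1^2$, with the two pullbacks of the character in Lemma \ref{l:family}, and let $m$ be a large prime. By Proposition \ref{p:t}, the value $t_{K_m,\omega}((\chi-1)(\chi'-1))$ is a function of $(\chi|_{\mu_K},\chi'|_{\mu_K})$. By Proposition \ref{p:affine} and the geometric surjectivity of $(\lambda,\lambda)$, this function on $(\mu_K^\vee)^2$ is a constant times a homomorphism. It equals $1$ on both axes, so it equals $1$. Apply Lemma \ref{l:descent}.
\end{proof}

Put $t=t_{K,\omega}$. Lemma \ref{l:mult} holds over every base field. So for each open $H\subset\cG$ there is $z_H\in\mu_H$ with
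\[t_H(\chi-1)=\chi(z_H).\]
If $H$ is normal, conjugation invariance gives $z_H\in\mu_K$. Since transfer corresponds to inclusion of multiplicative groups, we have
\begin{equation}\label{e:rel}
\rho_\theta:=\Ind_H^\cG(\theta-1)-(\theta|_{K^\times}-1)\in\Ch^0(\cG),\qquad t(\rho_\theta)=\theta(z_H/z_\cG).
\end{equation}

\begin{lemma}\label{l:unram}
If $H$ corresponds to the unramified extension of degree $p$, then $z_H=z_\cG$.
\end{lemma}

\begin{proof}
By \eqref{e:rel} and Lemma \ref{l:descent}, it suffices to prove this over $K_m$ for large primes $m$. Let $S=\Z/p$ permute the factors of $Y_1^p$, and let $Y$ be an affine open subset of the quotient of the free locus. Induce the character $\chi$ of the first factor. This gives $j\colon G_\cK\to B\wr S$, where $B$ is the image of $\chi$, and inertia maps into $B^p$.

Let $\beta_1$ be the first coordinate on $B^p$. Let $\beta$ be the product of the coordinates, extended trivially to $S$. By Proposition \ref{p:affine}, the function
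\[f(x)=t_{K_m,\omega}(\rho\circ j_x),\qquad\rho=\Ind_{B^p}^{B\wr S}(\beta_1-1)-(\beta-1),\]
is affine. Applying the same construction to $\lambda$ gives a geometrically surjective homomorphism $\pi_1(Y)\to\mu_K^\vee\wr S\to\mu_K^\vee\times S$.

If $\Fr_x$ is trivial in $S$, then $\rho\circ j_x=\sum(\chi_i-1)-(\prod\chi_i-1)$ for linear characters $\chi_i$. So $f(x)=1$ by Lemma \ref{l:mult}. As $f$ is affine, it is then constant on the points whose Frobenius maps to a given generator of $S$.

Such a point comes from some $y\in Y_1(k_{pm})$, and $\rho\circ j_x=\rho_{\chi_y}$. The restriction $\chi_y|_{\mu_K}$ is the component of $\Fr_x$ in $\mu_K^\vee$, so it takes every value. By \eqref{e:rel}, all characters of $\mu_K$ take the same value on $z_H/z_\cG$. Hence $z_H=z_\cG$.
\end{proof}

\begin{lemma}\label{l:all}
For every $H$ of index $p$, we have $z_H=z_\cG$.
\end{lemma}

\begin{proof}
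Divide $t$ by the determinant of a lift of $z_\cG$, so that $t=1$ on linear characters. Write $z_b$ for $z_H$ when $H$ fixes $F=K(\sqrt[p]b)$. Then $t_H(\theta)=\theta(z_b)$. Taking $\theta=\chi\circ N_{F/K}$ shows that $z_b^p=1$.

Let $(\ ,\ )$ be the Hilbert symbol of order $p$. We claim that, for $b,b'$ independent in $K^\times/K^{\times p}$,
\begin{equation}\label{e:heis}
z_{b'}=1\ \text{ and }\ (b',(-1)^{p-1}b)\ne1\quad\Longrightarrow\quad z_b=1.
\end{equation}
Let $s$ generate $\Gal(F/K)$. The character $y\mapsto(b',N_{F/K}y)$ of $\widehat{F^\times}$ is nontrivial and kills $\widehat{K^\times}$. So it equals $\theta(sy/y)$ for some character $\theta$. The representation $\Ind\theta$ is irreducible and is unchanged by twisting with $(b',\cdot)$. It is therefore also induced from $K(\sqrt[p]{b'})$, which gives $\theta(z_b)=1$. Taking $y=\sqrt[p]b$ shows that $\theta$ is faithful on $\mu_p$. This proves \eqref{e:heis}.

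Let the unit $b_0$ define the unramified extension. Then $z_{b_0}=1$ by Lemma \ref{l:unram}. By \eqref{e:heis}, $z_b=1$ whenever $p\nmid v_K(b)$. These classes generate $K^\times/K^{\times p}$. Applying \eqref{e:heis} again gives $z_b=1$ for every unit $b$ such that $(-1)^{p-1}b$ is not a $p$-th power.

The remaining case is $p=2$ and $b=-1$, with $K(\sqrt{-1})/K$ ramified. The field $K(\sqrt{-1},\sqrt{b_0})$ is unramified quadratic over both $K(\sqrt{-1})$ and $K(\sqrt{-b_0})$. Lemma \ref{l:unram} over these two fields gives $z_{-1}=z_{-b_0}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:roots}]
Normalize $z_\cG=1$ as above. Applying Lemma \ref{l:all} along a chain of subgroups gives $z_H=1$ for every open $H$. So $t$ is trivial on $1$ and on all $\Ind_H^\cG(\chi-1)$, and these generate $\Ch(\cG)$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{A}]
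Let $G=\Gal(L/K)$. By (F2), it suffices to show that $u_K|_{\Ch(G)}$ lies in $\Det(O^t[G]^\times)$.

Suppose first that $G=P\times Q$ is nilpotent, with $P$ its Sylow $p$-subgroup. For $O$ unramified and large enough, $O[G]=\prod_\eta M_{\eta(1)}(O[P])$, where $\eta$ runs over the irreducible characters of $Q$. Write $\eta=\Ind_{Q'}^Q\omega$ with $\omega$ linear, and put $F=L^{P\times Q'}$. For $\rho\in\Ch(P)$ we have $u_K(\rho\otimes\eta)=u_F(\omega\rho)$. By Theorem \ref{t:roots}, this function of $\rho$ lies in $\Det(O[P]^\times)$ after enlarging $O$. This settles the nilpotent case.

In general, let $n$ be the prime-to-$p$ part of $|G|$, and let $E=\Q_p(\mu_{pn})$, a tame extension of $\Q_p$. The group $\Gal(E(\mu_{|G|})/E)$ is a $p$-group and fixes $\mu_n$. So the $E$-elementary subgroups of $G$ are nilpotent. The Witt--Berman induction theorem gives $1=\sum\Ind_{H_i}^G\alpha_i$, with $H_i$ nilpotent and $\alpha_i$ a virtual representation over $E$. Hence
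\[u_K(\rho)=\prod_iu_{L^{H_i}}(\alpha_i\cdot\rho|_{H_i})=\prod_i\Det(x_i)(\alpha_i\cdot\rho|_{H_i}),\qquad x_i\in O^t[H_i]^\times.\]
If $\alpha$ is a matrix representation over $O_E$ and $x=\sum x_hh$, then $\Det(x)(\alpha\rho)=\Det(\sum x_h\alpha(h)h)(\rho)$. This is the determinant of an invertible matrix over $O^t[G]$. The ring is semilocal, so it is also the determinant of a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The Bley--Burns conjecture is the vanishing of an element of $K_0(\Z[G],\Q)$, where $G=\Gal(N/F)$. By \cite[Theorem 4.1]{Br}, its $p$-component is $\sum_{v\mid p}\Ind_{G_w}^GR_{N_w/F_v}$. So Theorem \ref{A} gives (1). Part (1) implies (2) by \cite[Remark 4.2(iv)]{BB}, and (3) by \cite[Theorem 5.2]{BrB}.
\end{proof}

We end with the counterpart, for arbitrary Galois extensions, of the conductor formula for the trace pairing in \cite{Zh}.

\begin{corollary}\label{c:trace}
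In the notation of \S\ref{s:conj}, let $T_b=\sum_g\Tr_{L/K}(b\cdot gb)\,g$ be the Gram element of the trace lattice $O_K[G]b$. Let $N\mathfrak f(\rho)$ be the absolute norm of the Artin conductor. As functions of $\rho$, modulo $\Det(\Z_p[G]^\times)$,
\[\prod_\sigma\Det(\sigma T_b)(\rho)\equiv N\mathfrak f(\rho)\,\frac{\mathcal E_b(\rho+\bar\rho)}{\Eul(\rho+\bar\rho)}.\]
\end{corollary}

\begin{proof}
By Theorem \ref{A}, the function \eqref{e:R} lies in $\Det(O^t[G]^\times)$. Multiply its values at $\rho$ and $\bar\rho$. Use the identity $(\sum g(b)g^{-1})(\sum g(b)g)=T_b$, the relation $\tau(\rho)\tau(\bar\rho)=\det\rho(-1)N\mathfrak f(\rho)$, and the conductor formula for induced characters. The signs and unit constants are determinants. Finally apply (F2).
\end{proof}

\end{document}
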